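\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\B}{\mathbf B}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ee}{\mathbf e}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
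\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{BigTheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\theBigTheorem}{\Alph{BigTheorem}}
\begin{document}
\title[Gross--Zagier at an arbitrary prime]{The Iwasawa theoretic Gross--Zagier theorem at an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We relate cyclotomic derivatives of the Mazur--Tate elements of a weight two newform over an imaginary quadratic field to $p$-adic heights of Heegner points of conductor $p^s$. The form may be supercuspidal at $p$, and $p$ may be split, inert or ramified. For ordinary forms the result yields Howard's $\Lambda$-adic Gross--Zagier theorem. We also prove a formula for Heegner points of arbitrary conductor in which the $p$-adic height is replaced by the class group pairing.
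\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be any prime, and choose embeddings of $\Q^\alg$ into $\C$ and $\Q_p^\alg$. Let $f\in S_2(\Gamma_0(N),\C)$ be a normalized newform, $\cB_0$ its coefficient field, $\cA_0$ the ring of integers of $\cB_0$, and $\cB$ the closure of $\cB_0$ in $\Q_p^\alg$. Let $K\subset\C$ be an imaginary quadratic field with discriminant $D$, character $\epsilon$, and $2u$ units. We assume throughout that $f$ does not have complex multiplication by $K$. Put $\co_c=\Z+c\co_K$, let $H_c$ be the ring class field of $\co_c$, and let $\Cl_c$ be the ray class group of $K$ modulo $c$. Ray classes are represented by integral ideals $\fa$ prime to $c$, and $\sigma_\fa\in\Gal(H_c/K)$ is the Artin symbol.

The Rankin $L$-series of $f$ and a ray class character $\chi$ is
$$
L(f,\chi,\xi)=\sum_\fb b(\fb)\chi(\fb)\N(\fb)^{-\xi},\qquad
b(\fb)=\sum_{d\mid\fb,\ (d,N)=1}\epsilon(d)\,d\,a_{\N(\fb)/d^2}(f),
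$$
where $d$ runs over positive integers. Write $\ee(x)=e^{2\pi ix}$, and let $(f,f)$ be the integral of $|f|^2dx\,dy$ over a fundamental domain for $\Gamma_0(N)$. For $c\ge3$ and $\fa\in\Cl_c$ define, by analytic continuation,
\begin{equation}\label{symbol}
[\fa]_c=\frac{\sqrt{|D|}}{8\pi^2(f,f)}\sum_{0\ne\lambda\in\fa}
\frac{b(\lambda\fa^{-1})}{\N(\lambda\fa^{-1})^{\xi}}\,
\ee\Big(\Tr\frac{\lambda}{c\sqrt D}\Big)\bigg|_{\xi=1}.
\end{equation}
These are modular symbols of $f$ over $K$. They lie in $\cB_0$ and have bounded denominators (\S\ref{derivative}). The \emph{Mazur--Tate element} is $\Theta_c=\sum[\fa]_c\cdot\fa\in\cB_0[\Cl_c]$. If $\chi$ has conductor $c\co_K$, summing first over principal classes gives
\begin{equation}\label{interpolation}
\chi(\Theta_c)=\frac{\sqrt{|D|}\,L(f,\chi^{-1},1)}{8\pi^2(f,f)}
\sum_{\gamma\in(\co_K/c)^\times}\chi(\gamma\co_K)\,\ee\Big(\Tr\frac{\gamma}{c\sqrt D}\Big).
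\end{equation}
The cyclotomic derivative of $\Theta_{p^s}$ at a character $\eta$ of $\Gal(H_{p^s}/K)$ is
$$
\Theta'_{p^s}(\eta)=\sum_{\fa\in\Cl_{p^s}}[\fa]_{p^s}\,\eta(\sigma_\fa)\log_p\N(\fa).
$$
Up to the bounded denominators, it is well defined modulo $p^s$.

For a positive integer $M$ let $M^+$ be its largest divisor composed of primes split in $K$, and fix an ideal $\fn$ with $\co_K/\fn\cong\Z/N^+\Z$. Suppose that
\begin{equation}\label{H}
\ord_r(c)\ge\ord_r(N)\quad\text{for every prime $r$ not split in $K$.}
\end{equation}
Then $\co_c^\flat=N\Z+c\fn$ is an ideal of $\co_c$ with cyclic quotient of order $N$, and the isogeny $\C/\co_c^\flat\to\C/\co_c$ defines a Heegner point $h_c\in X_0(N)(H_c)$. We use the same symbol for the class of $(h_c)-(\infty)$ in $J=J_0(N)$. Let $e_f\in\End(J)\otimes\cB_0$ be the Hecke idempotent of $f$.

\begin{BigTheorem}\label{A}
Assume that the primes other than $p$ dividing $N$ split in $K$, and let $\langle\ ,\ \rangle$ be any cyclotomic $p$-adic height pairing on $J$, as in \eqref{height}. There is an integer $s_0$ such that for every $s\ge s_0$ and every character $\eta$ of $\Gal(H_{p^s}/K)$ of conductor $p^s$,
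$$
\Theta'_{p^s}(\eta)\equiv\sum_{\sigma\in\Gal(H_{p^s}/K)}\eta(\sigma)\,
\langle h_{p^s}^\sigma,\,e_fh_{p^s}\rangle_{H_{p^s}}\pmod{p^{s-s_0}}.
$$
\end{BigTheorem}

When $f$ is ordinary these congruences force an equality. Suppose $p\nmid N$ and that $X^2-a_p(f)X+p$ has a unit root $\alpha$. Let $\cL_f$ be the two-variable $p$-adic $L$-function, a bounded measure on $\varprojlim\Cl_{p^s}$, normalized so that $\chi(\cL_f)=\alpha^{-2s}\chi(\Theta_{p^s})$ for $\chi$ of conductor $p^s\co_K$, $s\ge2$. Put $z_s=\alpha^{-s}e_f(h_{p^s}-\alpha^{-1}h_{p^{s-1}})$.

\begin{Cor}\label{ordinary}
Under these hypotheses and those of Theorem \ref{A}, the canonical ordinary height pairing satisfies
$$
\int\eta\cdot(\log_p\circ\,\N)\,d\cL_f=\sum_{\sigma\in\Gal(H_{p^s}/K)}\eta(\sigma)\langle z_s^\sigma,z_s\rangle_{H_{p^s}}
$$
for all $s\ge1$ and all characters $\eta$ of $\Gal(H_{p^s}/K)$.
\end{Cor}

For $p$ odd and split, and $D\ne-3$ odd, the corollary is Howard's theorem \cite[Theorem A]{How05}, up to the normalization of $\cL_f$. That theorem extended Perrin-Riou's formula \cite{PR87} to the anticyclotomic tower, as conjectured by Mazur and Rubin \cite{MR02}. Disegni \cite{Dis17,Dis23,Dis22} has since treated the ordinary and potentially ordinary cases in great generality, so the corollary itself is not new. For nonordinary forms there are formulas of Kobayashi \cite{Kob13}, Castella--Wan \cite{CW16} and B\"uy\"ukboduk--Neamti \cite{BN26}, and critical slope is treated in \cite{BPS18}. In all of these works some twist of $f$ has finite slope at $p$. Theorem \ref{A} needs no such condition. It applies, for instance, to every non-CM elliptic curve at every prime of additive reduction, including $2$ and $3$.

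\begin{Rem}
The modulus in Theorem \ref{A} is best possible apart from the constant $s_0$, because the left side is not defined to greater precision. In infinite slope we do not construct a $p$-adic $L$-function, and we do not determine the height at a fixed $\eta$ exactly. The exclusion of complex multiplication by $K$ restricts Theorem \ref{A} only when $|D|$ is a power of $p$ dividing $N$.
\end{Rem}

Our second result is an equality in a finite group, and involves no distinguished prime. Let $\langle\ ,\ \rangle_{\Cl}$ be the pairing of Mazur and Tate \cite{MT83} with values in the ideal class group of $H_c$. We recall it in \S\ref{heights}, where we also check that $\mathfrak A\mapsto\N(\mathfrak A)^u$ induces a homomorphism $\rho$ from that class group to $(\Z/c^+\Z)^\times$. Let $\mu_K$ be the Dirichlet convolution of $\epsilon$ with the M\"obius function.

\begin{BigTheorem}\label{B}
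Assume that all primes dividing $N$ split in $K$. There is a positive integer $C$, depending only on $f$ and $K$ and clearing the denominators of $e_f$ and of all $[\fa]_c$, with the following property. For every $c$ with $c^+\ge3$ and every $\sigma\in\Gal(H_c/K)$ we have $\sum_{\sigma_\fa=\sigma}[\fa]_c=0$, and
$$
\sum_{\substack{\fa\in\Cl_c\\ \sigma_\fa=\sigma}}C[\fa]_c\otimes\N(\fa)^u
=\sum_{d\mid(c/c^+)}\mu_K(d)\,\rho\big\langle h_{c/d}^\sigma,\,(Ce_f)h_{c/d}\big\rangle_{\Cl}
$$
in $\cA_0\otimes(\Z/c^+\Z)^\times$. The pairing in the term indexed by $d$ is taken over $H_{c/d}$.
\end{BigTheorem}

Here $c$ may have factors in common with $ND$. If $c=c^+$ the right side has one term, and for $u=1$ the theorem computes $C\Theta_c$ to first order in the full cyclotomic direction $(\Z/c\Z)^\times$, tame part included. It is thus a Gross--Zagier formula of the refined type introduced in \cite{MT87}. For the refined conjectures over $\Q$ see \cite{BKS21,BH25}. The refined conjectures for Heegner points studied in \cite{Dar92,CS26} concern derivatives in the ring class direction instead.

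\subsection{Plan of the proof}

As in \cite{GZ86,PR87,How05}, we compare Fourier coefficients of a Rankin kernel with intersection numbers on $X_0(N)$. In the $p$-adic versions of this argument the $f$-component is extracted by a functional which is an eigenvector for $U_p$, and this is where finite slope is needed. We instead realize each symbol $[\fa]_c$ as the $f$-component of a classical form of level exactly $N$ (\S\ref{analytic}). The computation of its coefficients is modeled on Zagier's treatment of the Doi--Naganuma lift \cite{Zag75}. One Hecke operator $T$, independent of $c$, then extracts all of the symbols.

We build $T$ from operators $T_m$ with $m$ not the norm of an ideal of $K$. As in \cite{GZ86}, this removes self-intersections and all contributions of split primes (\S\ref{intersections}). In \S\ref{comparison} the remaining intersections are matched with the derivative of the kernel, through the relation between deformation lengths and local densities familiar from \cite{GK93} and the work of Kudla. This suffices for Theorem \ref{B}.

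For Theorem \ref{A} there remain terms at $p$, on the analytic as well as the geometric side. We do not compute them. In \S\ref{above p} we show that they become negligible after applying $\tau-1$, where $\tau$ generates $\Gal(H_{p^s}/H_{p^{s-1}})$; this operation changes the $\eta$-component only by a bounded factor. The gain of $p^s$ from a trace down the ring class tower is taken from \cite{Dis17,Dis23}.

\subsection{Notation and conventions}

A subscript $r$, for $r$ prime, denotes completion at $r$. We extend $\ee$ to $\Q_r$ through $\Q_r/\Z_r\subset\Q/\Z$. Artin symbols are arithmetic, $\ord_p(p)=1$, and $\log_p(p)=0$. Constants written $O(1)$ are independent of $s$, $\sigma$ and $\eta$.

Since $f$ does not have complex multiplication by $K$, we can fix an inert prime $\ell_0\nmid N$ with $a_{\ell_0}(f)\ne0$. A positive integer $m$ is \emph{good} if $(m,N)=1$ and $\ord_{\ell_0}(m)=1$. A good integer is not the norm of a fractional ideal of $K$. Conductors $c$ always satisfy \eqref{H}.

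\section{Preliminaries on elliptic curves}

\subsection{CM points}\label{CM}

If $r$ splits, identify $K_r$ with $\Q_r\times\Q_r$ so that $\fn_r=N\Z_r\times\Z_r$. Then $\co_{c,r}$ has basis $v_1=(1,1)$, $v_2=(0,c)$, and $\co^\flat_{c,r}$ has basis $Nv_1,v_2$. For any $r$ we have
\begin{equation}\label{flat}
\co^\flat_{c,r}=r^e\co_{c/r^e,r}\qquad\text{if }e=\ord_r(N)\le\ord_r(c).
\end{equation}
A proper fractional $\co_c$-ideal has the form $L=a\co_c$ for a finite idele $a$. Put $L^\flat=a\co_c^\flat$ and $h(L)=(\C/L^\flat\to\C/L)$. By the main theorem of complex multiplication $h(L)\in X_0(N)(H_c)$, and the Artin symbol of an idele $t$ carries $h(L)$ to $h(t^{-1}L)$.

Given a fractional $\co_K$-ideal $\fa$, equip $K$ with the forms
$$
Q(\lambda)=\N(\lambda)/\N(\fa),\qquad(\lambda,\mu)=\Tr(\lambda\bar\mu)/\N(\fa).
$$
The dual of a lattice $L$ is written $L^\vee$, so that $\fa^\vee=\fa/\sqrt D$. For $z\in K$ set
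$$
L(z)=\{\lambda\in\fa\mid(\lambda,z)\in\Z\}.
$$
We say that $(\fa,z)$ has \emph{conductor} $c$ if $z\co_K+\fa^\vee=c^{-1}\fa^\vee$. In that case each $\fa_r$ has a generator $a_r$ with $z\equiv a_r/(c\sqrt D)$ modulo $\fa_r^\vee$. Hence $L(z)_r=a_r\co_{c,r}$, and $L(z)$ is a proper $\co_c$-ideal. In computations at $r$ we may divide vectors by $a_r$, and values of $Q$ by the unit $Q(a_r)$, to reach the \emph{standard form}
$$
\fa=\co_K,\qquad Q=\N,\qquad z=1/(c\sqrt D),\qquad L(z)=\co_c.
$$

\subsection{Deformations}\label{deformations}

Fix a place of $\Q^\alg$ above a prime $\ell$. Put $s=\ord_\ell(c)$ and let $W$ be the Witt ring of $\mathbf F_\ell^\alg$. For a proper $\co_c$-ideal $L$, the curve $\C/L$ has potentially good reduction $\bar E$. It is the fiber at some point $t_0$ of the universal deformation of $\bar E$ over $W[[t]]$.

If $\ell$ splits then $\bar E$ is ordinary, and Serre--Tate theory shows that $t_0$ lies in $W_s=W[\mu_{\ell^s}]$. If $\ell$ is nonsplit then $\bar E$ is supersingular, and the formal group of $\C/L$ is a quasi-canonical lift of level $s$. In this case let $W_s$ be the integer ring of the abelian extension of $K\cdot W[1/\ell]$ corresponding to $\co_{c,\ell}^\times$. Its ramification degree over $W$ is
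$$
e_s=[K_\ell^\times:\Q_\ell^\times\co_{c,\ell}^\times].
$$
By \cite{Gro86} we have $t_0\in W_s$, and $t_0$ is a uniformizer if $s>0$.

The \emph{length} of a homomorphism between special fibers is the largest $n$ such that it lifts modulo the $n$th power of the maximal ideal. The next result is due to Gross for $s=0$ and to Keating in general.

\begin{Thm}[{\cite{Gro86}, \cite[Theorem 2.1]{Vol07}}]\label{keating}
Let $\ell$ be nonsplit, and let $\Pi$ be the maximal ideal of the quaternion order $\End(\bar E)\otimes\Z_\ell$. An element of $\co_{c,\ell}+\Pi^l$ which is not in $\co_{c,\ell}+\Pi^{l+1}$ has length, as an endomorphism of the quasi-canonical lift over $W_s$, equal to
$$
\len(s,l)=\sum_{0\le k\le\min(l,2s-1)}\ell^{\lfloor k/2\rfloor}+\frac{e_s}2\max(0,l+1-2s).
$$
\end{Thm}

Now take $\ell=p$ and $c=p^s$ with $s\ge2$. Class field theory identifies the group $\Gal(H_{p^s}/H_{p^{s-1}})$, of order $p$, with the Galois group of $W_s$ over $W_{s-1}$. Let $\tau$ be a generator.

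\begin{Lem}\label{ramification}
The following hold for large $s$.
\begin{enumerate}
\item For $w\mid p$, the trace to $\Q_p$ of an integer of $H_{p^s,w}$ lies in $p^{s-O(1)}\Z_p$.
\item $\ord_p(\tau t_0-t_0)\ge1/p$.
\item The kernel of $\C/L\to\C/L\co_{c/p}$ is the canonical subgroup.
\end{enumerate}
\end{Lem}

\begin{proof}
From $s=2$ on, the fields $H_{p^s,w}$ form a totally ramified $\Z_p$-tower, as do the fraction fields of the $W_s$. In such a tower the different has valuation $s+\mathrm{const}+O(p^{-s})$ by \cite[\S3.1]{Tat67}. This gives (a). It also shows that the different of $W_s/W_{s-1}$ has valuation tending to $1$. That valuation is $(p-1)\ord_p(\tau\pi-\pi)$ for a uniformizer $\pi$, which gives (b).

The valuation of the Hasse invariant is $0$ or $1/e_s$, so for large $s$ the canonical subgroup exists and is defined over $W_s$ \cite[Chapter 3]{Kat73}. Of the $p+1$ subgroups of order $p$, all but the one in (c) have quotients of conductor $p^{s+1}$. The $j$-invariants of those quotients are not in $W_s$, and (c) follows.
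\end{proof}

\section{The Mazur--Tate element}\label{analytic}

In this section $\fa$ is a fractional ideal and $m$ is good, so $Q(x)\ne m$ for all $x\in K$.

\subsection{Local densities}

For a prime $r$, a lattice $L\subset\fa$, $x\in K_r$ and $k\ge0$, put
\begin{equation}\label{Delta}
\Delta_k(L,x)=\sum_{\delta\in(\Z/r^k\Z)^\times}\int_{L_r}
\ee\Big(\frac{\delta^{-1}Q(\lambda)-(\lambda,x)+\delta m}{r^k}\Big)d\lambda,
\end{equation}
where $L_r$ has volume one. This depends only on $x$ modulo $r^kL_r^\vee$. Translating $\lambda$ by $r^kL_r$ shows that it vanishes unless $x\in L_r^\vee$. For $x\in L_r^\vee$ and $n=m-Q(x)$, the substitution $\lambda\mapsto\delta\lambda$ gives
\begin{equation}\label{nu}
\Delta_k(L,x)=\nu_k-\nu_{k-1},\qquad
\nu_k=r^k\vol\{\lambda\in L_r\mid Q(\lambda-x)+n\equiv0\bmod r^k\},
\end{equation}
with $\nu_{-1}=0$. Define
$$
w_{r,k}(x)=\sum_{i+j=k}(\epsilon(r)/r)^i\Delta_j(\fa,x).
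$$

\begin{Lem}\label{weights}
Let $n=m-Q(x)$ and $d_L=[L^\vee:L]$.
\begin{enumerate}
\item $\Delta_k(L,x)=0$ for $k>\ord_r(4rd_Ln)$.
\item If $r\nmid D$, then $w_{r,k}(x)$ is $\epsilon(r)^k$ when $x\in\fa_r$ and $r^k\mid n$, and is $0$ otherwise.
\item If $r\mid D$, then $w_{r,k}(x)=\Delta_k(\fa,x)\in r^{-1}\Z$.
\end{enumerate}
In particular $w_{r,k}(x)=0$ unless $x\in\fa_r^\vee$ and $k\le\ord_r(4D^2n)$.
\end{Lem}

\begin{proof}
We may assume that $x$ is in the dual lattice. The coset $L_r-x$ is stable under multiplication by $1+2rd_L\Z_r$. The image of its Haar measure under $Q$ is therefore invariant under $1+4rd_L\Z_r$, and so has constant density on $-n(1+4rd_L\Z_r)$. This proves (a).

If $r\nmid D$, the mean of $\ee(\delta Q(\lambda)/r^j)$ over $\fa_r$ is $(\epsilon(r)/r)^j$. Hence $w_{r,k}(x)=(\epsilon(r)/r)^k\sum_{\delta\bmod r^k}\ee(\delta n/r^k)$, proving (b).

Finally, $r^{2k}\Delta_k(\fa,x)$ is the trace from $\Q(\mu_{r^k})$ of the Gauss sum
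$$
g=\sum_{\lambda\in\fa/r^k\fa}\ee\big((Q(\lambda-x)+n)/r^k\big).
$$
Expanding $g\bar g$ shows that it is divisible by $r^{2k}$. There is only one prime above $r$, so $r^k\mid g$. Traces of integers of $\Q(\mu_{r^k})$ are divisible by $r^{k-1}$, and (c) follows.
\end{proof}

\subsection{The kernel}

For any $z\in K$, define $[\fa,z]$ by the right side of \eqref{symbol} with the exponential replaced by $\ee((\lambda,z))$. It is unchanged when $\fa$ and $z$ are multiplied by the same element of $K^\times$.

\begin{Prop}\label{kernel}
The series defining $[\fa,z]$ continues to $\xi=1$. There is a form $G_z\in M_2(\Gamma_0(N),\C)$ whose orthogonal projection to $\C f$ is $[\fa,z]f$, and whose $m$th coefficient, for every good $m$, is the finite sum
$$
a_m(G_z)=-\sum_{\substack{x\in K\\Q(x)<m}}\ \sum_{\substack{B>0\\N\mid B}}\ \prod_rw_{r,\ord_r(B)}(x-Bz).
$$
\end{Prop}

\begin{proof}
In this proof $\tau$ is a point of the upper half plane, with imaginary part $y$. Put $\theta_z(\tau)=\sum_{\lambda\in\fa}\ee(Q(\lambda)\tau+(\lambda,z))$, and for $\mathrm{Re}(\xi)$ large put
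$$
G(\tau,\xi)=\frac{\sqrt{|D|}}{2\pi}\sum_{d\ge1}\frac{\epsilon(d)}{d^{1+2\xi}}
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(N/(N,d))}(y^\xi\theta_{dz})|_2\gamma,
$$
where $\Gamma_\infty$ is the stabilizer of $\infty$ in $\mathrm{SL}_2(\Z)$. This has weight two for $\Gamma_0(N)$.

For a suitable multiple $M$ of $ND$ with $Mz\in\fa^\vee$, all the $\theta_{dz}$ lie in $M_1(\Gamma_1(M))$, and the diamond operators act by $\langle d'\rangle\theta_{dz}=\epsilon(d')\theta_{d'dz}$. Write $d=d_1d_2$ with $d_1\mid M^\infty$ and $(d_2,M)=1$, and let $(n_1,n_2)$ be $d_2$ times the bottom row of $\gamma$. For fixed $d_1$, both the form $\epsilon(d_2)\theta_{dz}|_1\gamma$ and the condition on $\gamma$ depend only on $(n_1,n_2)$ modulo $M$. The sum over $d_2$ and $\gamma$ is therefore a finite sum of holomorphic weight one forms multiplied by series
$$
\sum y^\xi(n_1\tau+n_2)^{-1}|n_1\tau+n_2|^{-2\xi}
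$$
taken over a residue class modulo $M$. By Hecke \cite{Hec27} these series continue in $\xi$, with moderate growth, and are holomorphic modular forms at $\xi=0$. The result depends only on $d_1$ modulo $M$, and $\sum d_1^{-1-2\xi}$ converges for $\mathrm{Re}(\xi)>-1/2$. Hence $G_z=G(\tau,0)$ lies in $M_2(\Gamma_0(N),\C)$.

The terms with $(d,N)>1$ have lower level and are orthogonal to the newform $f$. Unfolding the others, and collecting terms according to $d\lambda$, gives
$$
(G(\cdot,\xi),f)=\frac{\sqrt{|D|}}{2\pi}\frac{\Gamma(1+\xi)}{(4\pi)^{1+\xi}}
\sum_{0\ne\lambda\in\fa}\frac{b(\lambda\fa^{-1})\,\ee((\lambda,z))}{Q(\lambda)^{1+\xi}}.
$$
This proves the claims about $[\fa,z]$.

If $\gamma$ has bottom row $(A,\delta)$ with $A>0$, Poisson summation over $A\fa$ gives
$$
\theta_z|_1\gamma=\frac{-i}{A\sqrt{|D|}}\sum_{x\in Az+\fa^\vee}\ee\big(Q(x)(\tau+\delta/A)\big)
\sum_{\lambda\in\fa/A\fa}\ee\Big(\frac{\delta^{-1}Q(\lambda)-(\lambda,x-Az)}{A}\Big),
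$$
with $\delta^{-1}$ taken modulo $A$. The identity coset does not contribute to the coefficient of $\ee(m\tau)$, since $Q$ does not represent $m$. Apply the formula to $dz$, sum over $\delta$ in each class modulo $A$, and put $B=Ad$. The condition on $\gamma$ becomes $N\mid B$. By the Chinese remainder theorem, the sum over $\lambda$ and $\delta$ modulo $A$ is $A^2\prod_r\Delta_{\ord_r(A)}(\fa,x-Bz)$. The coefficient of $\ee(m\tau)$ in $G(\tau,\xi)$ is thus
$$
\frac{-i}{2\pi}\sum_{x\in K}V(m-Q(x),\xi)\sum_{B>0,\ N\mid B}B^{-2\xi}\prod_rw_{r,\ord_r(B)}(x-Bz),
$$
where $V(n,\xi)=y^\xi\int_{\mathrm{Im}\,\tau=y}\tau^{-1}|\tau|^{-2\xi}\ee(-n\tau)\,d\tau$.

Only $x\in\Z z+\fa^\vee$ occur, and by Lemma \ref{weights} only those $B$ occur which divide a fixed multiple of $n=m-Q(x)\neq0$. The function $V(n,\xi)$ is entire in $\xi$ and decays exponentially as $n\to-\infty$, so we may set $\xi=0$ term by term. Since $V(n,0)$ is $-2\pi i$ for $n>0$ and $0$ for $n<0$, the formula follows.
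\end{proof}

\subsection{The derivative}\label{derivative}

Choose a prime $\ell_1\equiv1\pmod N$ different from $\ell_0$. By strong multiplicity one, some $\cB_0$-linear combination $T'$ of the $T_m$ with $(m,N\ell_0)=1$ acts on $M_2(\Gamma_0(N),\C)$ as the projection to $\C f$. Since $a_{\ell_1}(f)\ne\ell_1+1$, a suitable scalar multiple
\begin{equation}\label{T}
T=\sum_{m\text{ good}}n_mT_m\qquad(n_m\in\cA_0)
\end{equation}
of $(T_{\ell_1}-\ell_1-1)T_{\ell_0}T'$ acts as $C_0$ times this projection, with $C_0$ a positive integer. We take the scalar so divisible that $T$ is $T_{\ell_1}-\ell_1-1$ times a combination with coefficients in $\cA_0$. Fix $T$, and put $C=|D|C_0$. Then
\begin{equation}\label{extraction}
C_0[\fa,z]=a_1(TG_z)=\sum_mn_ma_m(G_z),
\end{equation}
so Lemma \ref{weights} shows that $C[\fa,z]\in\cA_0$ for all $\fa$ and $z$.

Let $(\fa,z)$ have conductor $c$, and let $x\in K$ satisfy $n=m-Q(x)>0$. For a prime $r$ put $s=\ord_r(c)$, and regard $(\Z/r^s\Z)^\times$ as a direct factor of $(\Z/c\Z)^\times$. Let $r_*\in(\Z/c\Z)^\times$ be congruent to $1$ modulo $r^s$ and to $r$ modulo $c/r^s$. Writing $\{t\}$ for group elements in $\Q[(\Z/c\Z)^\times]$, set
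$$
\cF_r(x)=\sum_{k\ge\ord_r(N)}\ \sum_{t\in(\Z/r^s\Z)^\times}w_{r,k}(x-r^ktz)\,\{tr_*^{-k}\}.
$$
The sum is finite, and it equals $1$ for almost all $r$. Let $F_r(x;X)$ be the polynomial obtained by writing $X^k$ in place of $\{tr_*^{-k}\}$. Apply Proposition \ref{kernel} to $tz$, and use the classes of $tB/r^{\ord_r(B)}$ modulo $r^s$ as new variables. This gives
\begin{equation}\label{product}
\sum_{t\in(\Z/c\Z)^\times}a_m(G_{tz})\{t\}=-\sum_{Q(x)<m}\prod_r\cF_r(x).
\end{equation}
Let $\Diff(x)$ be the set of primes $r$ with $-n\notin Q(K_r)$. It consists of nonsplit primes. Since $-n<0$, Hilbert reciprocity shows that its cardinality is odd.

\section{The height pairings}\label{heights}

Let $Y,Z$ be divisors of degree zero, with disjoint supports, on $X_0(N)$ over a number field $H$. For a finite place $w$, let $(Y,Z)_w\in\Q$ be the N\'eron symbol. It is the intersection number of the closures on a regular model, after one of them has been corrected by a vertical divisor so as to be orthogonal to the components of the special fiber. It satisfies $(\mathrm{div}\,g,Z)_w=\ord_wg(Z)$, and a finite extension multiplies it by the ramification degree.

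\subsection{The class group pairing}

If all the $(Y,Z)_w$ are integers, define $\langle Y,Z\rangle_{\Cl}$ to be the class of the ideal $\prod_w\mathfrak p_w^{-(Y,Z)_w}$. Both the condition and the class depend only on the images of $Y$ and $Z$ in $J(H)$. For fixed $Y$ the pairing is a homomorphism on a subgroup of $J(H)$, and we extend it $\cA_0$-linearly.

\begin{Lem}
If $a\in H_c^\times$ is prime to $c^+$ then $\N_{H_c/\Q}(a)^u\equiv1\pmod{c^+}$. Hence the homomorphism $\rho$ of the introduction is well defined.
\end{Lem}

\begin{proof}
Let $w$ lie over a prime $r\mid c^+$, and let $a'\in\Z_r^\times$ be the norm of a unit of $H_{c,w}$. The idele of $K$ which is $a'$ at the place below $w$, and $1$ elsewhere, acts trivially on $H_c$. It therefore lies in $\zeta\hat\co_c^\times$ for some $\zeta\in\co_K^\times$. Comparing the two components at $r$ gives $a'\equiv\zeta/\bar\zeta\pmod{c\Z_r}$, and $(\zeta/\bar\zeta)^u=1$. Now multiply over $w\mid r$. Norms from $H_c$ are positive, so $\N_{H_c/\Q}(a)$ is also the norm of the ideal $(a)$.
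\end{proof}

\subsection{$p$-adic heights}

Let $\cP$ be the Poincar\'e biextension of $J\times J$ by $\mathbf G_m$, with origin $o$ above $(0,0)$. The divisors $Y,Z$ determine a point $Y\star Z$ of $\cP$ above their classes. It varies algebraically with $Y$ and $Z$, and $(Y+\mathrm{div}\,g)\star Z=g(Z)\cdot(Y\star Z)$. A \emph{splitting} is a Galois equivariant function
$$
\Log:\cP(\Q_p^\alg)\to\Q_p^\alg\otimes_{\Q_p}\cB
$$
which is additive for both group laws, satisfies $\Log(ay)=\log_p(a)+\Log(y)$ for scalars $a$, and is rigid analytic near $o$. Splittings exist whatever the reduction of $J$; each splitting of the Hodge filtration provides one \cite{MT83,Zar90,Nek93}. The associated \emph{cyclotomic $p$-adic height pairing} on $J(H)\otimes\cB$ is
\begin{equation}\label{height}
\langle Y,Z\rangle_H=\sum_{w\mid p}\Tr_{H_w/\Q_p}\Log(Y\star Z)-\sum_{w\nmid p}(Y,Z)_w\log_p\N(w).
\end{equation}
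Our sign is that of the N\'eron--Tate pairing.

\begin{Lem}\label{discs}
Fix a rational number $\delta>0$. Let $\mathbf D$ be the closed unit disc over any finite extension of $W[1/p]$, and let $\psi:\mathbf D^2\to\cP$ be a rigid analytic map with $\psi(0,0)=o$. Then $\Log\psi(t,t')$ is bounded, by a constant independent of $\psi$ and of the extension, at the points with $\ord_p(t),\ord_p(t')\ge\delta$ and $\psi(t,t')\in\cP(\Q_p^\alg)$.
\end{Lem}

\begin{proof}
Fix a finite extension of $\Q_p$ over which $J$ is semistable. The biextension extends over the square of the identity component of the N\'eron model, and this model commutes with further base change. We may assume the field of definition of $\psi$ contains this extension.

By the N\'eron property for smooth formal schemes \cite[Theorem 6.2]{BS95}, the map $\mathbf D^2\to J\times J$ extends to the formal affine plane. By connectedness it lands in the identity component. Thus $\psi$ is a trivialization, on the generic fiber, of a $\mathbf G_m$-torsor on the formal plane. The special fiber is reduced and irreducible, so $\psi$ is a constant multiple of an integral trivialization. The constant is a unit because $\psi(0,0)=o$. Hence $\psi$ is a morphism of formal schemes, and $\psi(t,t')$ lies in the fixed ball $U$ of points congruent to $o$ modulo $p^\delta$.

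Multiplication by $p$ for both group laws is given near $o$ by integral power series whose linear terms are divisible by $p$. A fixed iterate of it therefore carries $U$ into a ball on which $\Log$ is bounded. It multiplies $\Log$ by a fixed power of $p$, so $\Log$ is bounded on $U$.
\end{proof}

\section{Intersections on modular curves}\label{intersections}

Let $(\fa,z)$ have conductor $c>1$, and put $L=L(z)$. We compute the symbols $((h_c)-(\infty),Th(L))_w$, extended $\cA_0$-linearly.

\begin{Lem}\label{no isogeny}
There is no isogeny of good degree between two curves $\C/L'$ and $\C/L''$ with $L',L''$ proper $\co_c$-ideals. The same holds for their reductions above a split prime.
\end{Lem}

\begin{proof}
In both cases the endomorphism algebra is $K$, so every isogeny comes from an element of $K^\times$. Its degree is then the norm of a fractional $\co_K$-ideal.
\end{proof}

\begin{Prop}\label{split}
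If $w$ lies above a split prime $\ell$, then $((h_c)-(\infty),Th(L))_w=0$.
\end{Prop}

\begin{proof}
Enlarge the local field so that it contains $\mu_N$ and all points involved are rational. The Katz--Mazur model of $X(N)$ is smooth away from the supersingular points, and its components in characteristic $\ell$ are distinguished by the kernel of the level structure $(\Z/N\Z)^2\to\bar E(\mathbf F_\ell^\alg)$ \cite[Chapters 10 and 13]{KM85}. Its quotient is a model of $X_0(N)$, again smooth away from the supersingular points. Resolve the singularities of the quotient.

An isogeny of degree $\ell_1\equiv1\pmod N$ transports a level structure without changing either its Weil pairing or that kernel. So if $P$ has ordinary reduction, all points of $T_{\ell_1}P$ specialize to the same component as $P$. As $T$ is divisible by $T_{\ell_1}-\ell_1-1$, the closure of $Th(L)$ needs no vertical correction. It does not meet $\infty$, because CM curves have integral $j$-invariant. It does not meet $h_c$, by Lemma \ref{no isogeny}.
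\end{proof}

Now let $w$ lie above a nonsplit prime $\ell\nmid N$. Then $X_0(N)$ is smooth at $\ell$, and
\begin{equation}\label{smooth}
((h_c)-(\infty),Th(L))_w=\sum_mn_m\,i_w(h_c,T_mh(L)),
\end{equation}
where $i_w$ is the intersection number of the closures. For $\Gamma_0(N)$-structures $P,P'$ over $W_s$ with no isogeny of degree $m$ in characteristic zero, one has
\begin{equation}\label{homs}
i(P,T_mP')=\frac12\sum_\phi\mathrm{length}(\phi),
\end{equation}
summed over the isogenies $\phi$ of degree $m$ between the special fibers which respect the level structures. Indeed, on the product of the two deformation spaces the locus where $\phi$ lifts is a Cartier divisor flat over $W$. The sum of these divisors over $\phi$ modulo $\pm1$ is the pullback of the correspondence $T_m$, since this is so in characteristic zero. See \cite[Chapter III]{GZ86}, \cite{Con04} and \cite[\S4]{GK93}.

For $x\in K$ with $n=m-Q(x)>0$ and any prime $r$, let $O_r(L,x)$ be the number of $\co_{c,r}^\times$-conjugacy classes of $\beta\in\End_{\Q_r}(K_r)$ such that
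\begin{equation}\label{orbits}
\beta(\lambda)=x\lambda+y\bar\lambda\ \text{ for some }y\in K_r,\quad
\det\beta=m\N(\fa),\quad\beta\co_{c,r}\subset L_r,\quad\beta\co^\flat_{c,r}\subset L_r^\flat.
\end{equation}
For $\ell\in\Diff(x)$ put
$$
\len_\ell(L,x)=\len(\ord_\ell(c),l),\qquad l=\max_{\lambda\in L_\ell}\ord_\ell\big(Q(x-\lambda)+n\big).
$$

\begin{Prop}\label{nonsplit}
For $m$ good and $\ell\nmid N$ nonsplit,
$$
\sum_{w\mid\ell}i_w(h_c,T_mh(L))\ord_\ell\N(w)
=\sum_{\substack{Q(x)<m\\\Diff(x)=\{\ell\}}}\len_\ell(L,x)\prod_{r\ne\ell}O_r(L,x).
$$
\end{Prop}

\begin{proof}
The left side is the sum, over all embeddings $H_c\to\Q_\ell^\alg$, of the intersection numbers normalized by $\ord_\ell(\ell)=1$. The two embeddings of $K$ contribute equally because $\ell$ is nonsplit. By \eqref{homs} the left side is thus
$$
e_s^{-1}\sum_t\sum_\phi\mathrm{length}(\phi),
$$
where $t$ runs over ideles representing $\Pic(\co_c)$, and $\phi$ over isogenies of degree $m$ from the reduction of $h(t\co_c)$ to that of $h(tL)$.

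The identity of $\C$ is a quasi-isogeny between any two of the curves involved, so their reductions have a common endomorphism algebra $\B\supset K$. It is ramified at $\ell$ and $\infty$, and $\B_r=\End_{\Q_r}(K_r)$ for $r\ne\ell$. Extend $Q$ to $\B$ using the reduced norm. A quasi-isogeny of supersingular curves is integral at $\ell$ once its degree is. The isogenies $\phi$ are therefore the $\beta\in\B$ with $Q(\beta)=m$ for which $t_r^{-1}\beta t_r$ satisfies the two inclusions of \eqref{orbits} at every $r\ne\ell$.

Write $\beta=x+\beta^-$ with $x\in K$ and $\beta^-$ orthogonal to $K$. The form $Q$ on the orthogonal complement of $K$ is positive, and is locally equivalent to $(K_r,-Q)$ exactly for $r\ne\ell$. By Hasse--Minkowski, $Q(\beta^-)=n$ is solvable if and only if $n>0$ and $\Diff(x)=\{\ell\}$. By Hilbert's Theorem 90, $K^\times/\Q^\times$ then acts simply transitively on the solutions by conjugation, and the same holds locally. Since $\co_c^\times=\{\pm1\}$, the sum over $t$ and $\beta^-$ unfolds to a sum over
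$$
\hat K^\times/\Q^\times\hat\co_c^\times=\bigoplus_rK_r^\times/\Q_r^\times\co_{c,r}^\times.
$$
The factor at $r\ne\ell$ contributes $O_r(L,x)$, and the factor at $\ell$ has $e_s$ elements. Finally, a generator $a_\ell$ of $L_\ell$ identifies the $\ell$-divisible groups of the two curves. By the Serre--Tate theorem and Theorem \ref{keating}, applied to $a_\ell^{-1}\beta$, the length of $\beta$ is $\len_\ell(L,x)$.
\end{proof}

\section{Comparison of local factors}\label{comparison}

Keep the notation of \S\ref{intersections}. Fix $x$ and a prime $r$, and put $s=\ord_r(c)$. For $0\le i\le s$, the lattice $L_i=L(r^iz)$ is a proper ideal of $\co_{c/r^i}$.

\begin{Prop}\label{matching}\
\begin{enumerate}
\item If $r$ splits, then $F_r(x;1)=O_r(L,x)$.
\item If $r\nmid N$ is nonsplit, then $F_r(x;1)=\sum_{i=0}^s\mu_K(r^i)O_r(L_i,x)$.
\item If $r\mid c$ is nonsplit, then $F_r(x;1)-O_r(L,x)$ depends on $z$ only through $rz$ modulo $\fa^\vee$.
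\item If $r\in\Diff(x)$, then $x\in\fa_r^\vee$ and $F_r(x;1)=0$. If moreover $r\nmid N$, then
$$
-F_r'(x;1)=\sum_{i=0}^s\mu_K(r^i)\len_r(L_i,x).
$$
\end{enumerate}
\end{Prop}

The proof occupies this section. We use the standard form of \S\ref{CM} and omit the subscript $r$ on lattices.

\subsection{Split primes}

Write $x=(x_1,x_2)$. Up to a unit of $\Z_r$ we have $z=c^{-1}(1,-1)$. Let $U=\Z_r^\times\cap(1+c\Z_r)$. By Lemma \ref{weights}(b), $F_r(x;1)$ counts the $B\in\Q_r^\times/U$ such that
\begin{equation}\label{split count}
B\in N\Z_r,\qquad x_1-\frac Bc,\ x_2+\frac Bc\in\Z_r,\qquad
m-\Big(x_1-\frac Bc\Big)\Big(x_2+\frac Bc\Big)\in B\Z_r.
\end{equation}
A map $\beta$ satisfying the first two conditions of \eqref{orbits} is a matrix with diagonal entries $x_1,x_2$ and determinant $m\ne x_1x_2$. Call its upper right entry $-B/c$. Then $B$ modulo $U$ classifies $\beta$ up to conjugation by $\co_c^\times$. In the basis $v_1,v_2$ of \S\ref{CM},
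$$
\beta=\begin{pmatrix}x_1-B/c&-B\\A&x_2+B/c\end{pmatrix},
$$
with $A$ determined by $\det\beta=m$. This preserves $\co_c$ and $\co_c^\flat$ exactly when its entries are integral and $N\mid B$. Those are the conditions \eqref{split count}, which proves (a).

\subsection{Nonsplit primes}

Assume first that $r\nmid N$, and abbreviate $\epsilon=\epsilon(r)$. For $0\le i\le s$ put
$$
P_i(X)=\sum_j\Delta_j(L_i,x)X^j.
$$
This is a polynomial by Lemma \ref{weights}(a). For $i>s$ put $P_i=r^{s-i}P_s$. Replacing $x$ by $x-r^{i+j}tz$ multiplies the integrand of $\Delta_j(\fa,x)$ by $\ee(t(\lambda,r^iz))$. Hence
$$
\sum_j\sum_{t\bmod r^s}\Delta_j(\fa,x-r^{i+j}tz)X^j=r^iP_i(X)\qquad(i\ge0).
$$
For $s>0$, removing the $t$ divisible by $r$ gives $F_r=\sum_{i\ge0}(\epsilon X)^i(P_i-P_{i+1})$. Summing the geometric tail, we obtain
\begin{equation}\label{F and P}
F_r(x;X)=\sum_{i=0}^{s-1}A_iP_i+\frac{A_sP_s}{1-\epsilon X/r},\qquad
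A_0=1,\quad A_i=(\epsilon X)^i-(\epsilon X)^{i-1}.
\end{equation}
This also holds for $s=0$, directly from the definitions. Note that $A_i(1)=\mu_K(r^i)$.

\begin{Lem}\label{density}
Put $\kappa_i=1$ for $i<s$ and $\kappa_s=1-\epsilon/r$. Then $P_i(1)=\kappa_iO_r(L_i,x)$. If $r\in\Diff(x)$, then $x\in\fa^\vee$, $P_i(1)=0$, and $-P_i'(1)=\kappa_i\len_r(L_i,x)$.
\end{Lem}

\begin{proof}
In standard form $L_i$ is an order $\co=\Z_r+\Z_r\omega$. The map $\beta(\lambda)=x\lambda+y\bar\lambda$ has determinant $m$ if and only if $\N(y)=-n$. Evaluating it at $1$ and $\omega$ shows that
\begin{equation}\label{End}
\beta\co\subset\co\iff x+y\in\co\ \text{ and }\ x\in(\omega-\bar\omega)^{-1}\co=\co^\vee.
\end{equation}
For the first claim we may thus assume $x\in\co^\vee$. By \eqref{nu}, $P_i(1)=\lim\nu_k$. This is the measure of the set $\{y\in\co-x\mid\N(y)=-n\}$ for the differential form $dy/((\omega-\bar\omega)y)$.

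Conjugation by $t\in\co^\times$ multiplies $y$ by $\bar t/t$. For $t=1+a\omega$ the form pulls back to $\pm da/\N(t)$, and similarly on the other affine chart of the projective line $K_r^\times/\Q_r^\times$. So every residue disc of that line consisting of units of $\co$ has measure $1/r$. There are $r+1$ such discs if $\co$ is maximal and $r$ is inert, and $r$ such discs otherwise. Each orbit therefore has measure $\kappa_i$, proving the first claim.

Let $r\in\Diff(x)$. Then there is no $y$, so $P_i(1)=0$. Instead, the quaternion division algebra over $\Q_r$ contains an element $\beta=x+\beta^-$ with $\beta^-$ orthogonal to $K_r$ and of reduced norm $n$. As $\beta$ has reduced norm $m$, it is integral, and so $x\in\co_K^\vee$. The reduced norm of $\beta-\lambda$ is $Q(x-\lambda)+n$. With $l$ as in the definition of $\len_r(L_i,x)$, it follows that
$$
\nu_k=r^k/[\co:\co\cap\Pi^k]\quad(k\le l),\qquad\nu_k=0\quad(k>l).
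$$
Put $s'=s-i$. For $k<2s'$ the displayed quotient is $r^{\lfloor k/2\rfloor}$. For $k\ge2s'$ it is $r^{s'}$ if $r$ is ramified, and alternates between $r^{s'}$ and $r^{s'-1}$ if $r$ is inert. In the inert case, $l\ge2s'$ forces $x\in\co$, so that $l=\ord_r(n)$ is odd. Comparing with Theorem \ref{keating} gives $-P_i'(1)=\sum_k\nu_k=\kappa_i\len(s',l)$.
\end{proof}

With \eqref{F and P}, this proves (b), (c) and (d) for $r\nmid N$.

Finally let $e=\ord_r(N)>0$, so that $e\le s$ by \eqref{H}. We claim that imposing the level at $r$ multiplies both $F_r(x;X)$ and $O_r(L,x)$ by the characteristic function of the condition $x\in r^{e-s}\co_K^\vee$. A nonzero term of $F_r$ has $x-r^ktz\in\co_K^\vee$, and $z$ generates $r^{-s}\co_K^\vee$. For such a term, the condition is thus equivalent to $k\ge e$. On the other side, suppose $\beta$ preserves $\co_c$. By \eqref{flat} and \eqref{End}, it preserves $\co_c^\flat$ exactly when $x$ lies in $\co_{c/r^e}^\vee=\co_c^\vee\cap r^{e-s}\co_K^\vee$. This proves the claim. In the original coordinates the condition reads $x\in r^{e-s}\fa_r^\vee$, which does not involve $z$. So (c) and (d) follow from the case already treated, and Proposition \ref{matching} is proved.

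\section{The terms above $p$}\label{above p}

In this section $c=p^s$ with $s$ large, $\tau$ generates $\Gal(H_{p^s}/H_{p^{s-1}})$, and $m$ is a fixed good integer.

\begin{Prop}\label{geometric p}
For all proper $\co_c$-ideals $L,L'$ and all places $w\mid p$ of $H_c$,
$$
\Tr_{H_{c,w}/\Q_p}\Log\big((\tau-1)h(L)\star T_m(\tau-1)h(L')\big)\equiv0\pmod{p^{s-O(1)}}.
$$
\end{Prop}

\begin{proof}
By Lemma \ref{ramification}(a), it suffices to bound the value of $\Log$. Put $\delta=1/(2p)$. Let $t_0$ be the deformation parameter of $\C/L$, and let $\mathbf D$ be the disc $\ord_p(t-t_0)\ge\delta$.

On $\mathbf D$ the Hasse invariant has valuation $0$ or $1/e_s$. For large $s$ we can therefore divide by the canonical subgroup $\ord_p(N)$ times in succession, over all of $\mathbf D$. The prime-to-$p$ level structure of $h(L)$ extends uniquely to the universal deformation. By \eqref{flat} and Lemma \ref{ramification}(c), we obtain an analytic map $\iota:\mathbf D\to X_0(N)$ with $\iota(t_0)=h(L)$. By Lemma \ref{ramification}(b), $\ord_p(\tau t_0-t_0)\ge2\delta$, and $\iota(\tau t_0)=\tau h(L)$ because the construction is Galois equivariant. Define $t_0'$, $\mathbf D'$ and $\iota'$ in the same way from $L'$.

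We claim that for large $s$ no point $\iota(t)$ lies in the support of $T_m\iota'(t')$. Otherwise $\C/L$ and $\C/L'$ would admit an isogeny of degree $m$ modulo $p^\delta$. If $p$ splits, this contradicts Lemma \ref{no isogeny}.

If $p$ is nonsplit, forget the level structures and write the isogeny as $\beta=x+\beta^-$, as in the proof of Proposition \ref{nonsplit}. We have $x\in\fa^\vee$, by \eqref{End} away from $p$ (a computation valid for split primes too) and by Lemma \ref{density} at $p$. So $|D|n$ is a positive integer at most $m|D|$. Since $-n\notin Q(K_p)$, and $1+pD\Z_p$ consists of norms,
$$
\ord_p(Q(x-\lambda)+n)<\ord_p(pDn)\qquad\text{for all }\lambda\in K_p.
$$
Thus the integer $l$ of Theorem \ref{keating} is bounded independently of $s$, and so is the length of $\beta$. The length is eventually less than $\delta e_s$, which proves the claim.

The map $(t,t')\mapsto(\iota(t)-h(L))\star T_m(\iota'(t')-h(L'))$ is therefore analytic on $\mathbf D\times\mathbf D'$, and sends $(t_0,t_0')$ to $o$. Rescale the discs and apply Lemma \ref{discs} at the point $(\tau t_0,\tau t_0')$.
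\end{proof}

When $p$ is nonsplit the kernel also has a term at $p$.

\begin{Prop}\label{analytic p}
Fix $\fa$, and fix $x\in K$ with $Q(x)<m$ and $p\in\Diff(x)$. For $(\fa,z)$ of conductor $p^s$ put
$$
E(z)=\sum_{k\ge\ord_p(N)}\ \sum_{t\in(\Z/p^s\Z)^\times}w_{p,k}(x-p^ktz)\log_p(t).
$$
If $pz'\equiv pz\pmod{\fa^\vee}$, then $E(z')\equiv E(z)\pmod{p^{s-O(1)}}$.
\end{Prop}

\begin{proof}
Put $y=p^sz$, a generator of $\fa_p^\vee$. Index the terms by $v=p^{k-s}t$, taken in $\Q_p^\times/(1+p^s\Z_p)$, so that $\log_p(t)=\log_p(v)$. Set
$$
\omega_y(v)=w_{p,s+\ord_p(v)}(x-vy),\qquad q_y(v)=m-Q(x-vy)=n+(x,y)v-Q(y)v^2.
$$
Since $x\in\fa_p^\vee$, Lemma \ref{weights} shows that $\omega_y(v)=0$ unless $v\in\Z_p$ and $\ord_pq_y(v)\ge s-O(1)$. In particular the condition $k\ge\ord_p(N)$ may be ignored. By \eqref{nu}, $\omega_y(v)$ is determined by $\ord_p(v)$, $q_y(v)$, and the class of $x-vy$ modulo $\fa_p$.

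The product of the roots of $q_y$ is $-n/Q(y)$. This is not a norm from $K_p$, hence not a square, so the roots are distinct and nonzero. As $y$ ranges over a compact set, the valuations of $v$ and of $q_y'(v)$ are uniformly bounded wherever $q_y(v)$ is sufficiently small. Choose a large $j$, independent of $s$ and $y$, and let $V=\{v\in\Z_p\mid q_y(v)\in p^j\Z_p\}$. By Hensel's lemma $V$ is a union of at most two discs. On each of them $\ord_p(v)$ is constant, and $q_y$ is a bijection onto $p^j\Z_p$ which multiplies all distances by one factor.

For $y'=p^sz'$ we have $y'\equiv y$ and $q_{y'}\equiv q_y$ modulo $p^{s-O(1)}$. So for large $s$ the polynomial $q_{y'}$ has the same discs and the same factors. On each disc, $v\mapsto v'=q_{y'}^{-1}(q_y(v))$ is then an isometry with $v'\equiv v\pmod{p^{s-O(1)}}$. It permutes the cosets of $1+p^s\Z_p$, and $\omega_{y'}(v')=\omega_y(v)$. The weights lie in $p^{-1}\Z$, so
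$$
E(z')-E(z)\equiv\sum_v\omega_y(v)\log_p(v'/v)\equiv0\pmod{p^{s-O(1)}}.
$$
This is the desired congruence.
\end{proof}

\section{Completion of the proofs}

Let $c\ge3$ and $\sigma=\sigma_\fa$. Take $z=-\N(\fa)/(c\sqrt D)$, so that $(\lambda,z)=\Tr(\lambda/(c\sqrt D))$. Then $(\fa,z)$ has conductor $c$, $L=L(z)$ is $\fa\cap\co_c$, and $h(L)^\sigma=h_c$. The pair $(h_c,h(L))$ is thus Galois conjugate to $(h_c^\sigma,h_c)$. The ray classes above $\sigma$ are the $t\fa$ with $t\in(\Z/c\Z)^\times/\{\pm1\}$, and $[t\fa]_c=[\fa,tz]$.

Since $\Diff(x)$ is never empty, Proposition \ref{matching}(d) shows that \eqref{product} has degree zero. By \eqref{extraction} we get $\sum_t[\fa,tz]=0$, which is the first claim of Theorem \ref{B}. Using this and pairing $t$ with $-t$, we find
\begin{equation}\label{fiber}
\sum_{\sigma_\fb=\sigma}C[\fb]_c\otimes\N(\fb)=\sum_{t\in(\Z/c\Z)^\times}C[\fa,tz]\otimes t
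\qquad\text{in }\cA_0\otimes(\Z/c\Z)^\times.
\end{equation}

Let $\partial:\Z[(\Z/c\Z)^\times]\to(\Z/c\Z)^\times$ be the homomorphism with $\partial\{t\}=t$. It satisfies
$$
\partial(\cF\mathcal G)=\partial(\cF)^{\deg\mathcal G}\,\partial(\mathcal G)^{\deg\cF}.
$$
We apply this to the elements $r^{\ord_r(D)}\cF_r(x)$, which are integral by Lemma \ref{weights}. The factors with $r\in\Diff(x)$ have degree zero, so $x$ contributes nothing if $\Diff(x)$ has more than one element. By \eqref{extraction} and \eqref{product}, the element \eqref{fiber} equals
\begin{equation}\label{master}
-\sum_m\sum_\ell\sum_{\substack{Q(x)<m\\\Diff(x)=\{\ell\}}}
n_m\otimes\partial\Big(|D|\,\cF_\ell(x)\prod_{r\ne\ell}F_r(x;1)\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Project \eqref{master} to $(\Z/c^+\Z)^\times$. The primes $\ell$ which occur are nonsplit, so $\cF_\ell(x)$ becomes $F_\ell(x;\{\ell\}^{-1})$. The value of $\partial$ in \eqref{master} then becomes $\ell$ raised to the power
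$$
-|D|F_\ell'(x;1)\prod_{r\ne\ell}F_r(x;1)
=|D|\sum_{d\mid(c/c^+)}\mu_K(d)\len_\ell(L(dz),x)\prod_{r\ne\ell}O_r(L(dz),x),
$$
by Proposition \ref{matching}. Here $L(dz)=\fa\cap\co_{c/d}$ and $c/d>1$.

No nonsplit prime divides $N$. So Propositions \ref{split} and \ref{nonsplit}, with \eqref{smooth}, compute all the N\'eron symbols of $(h_{c/d}^\sigma)-(\infty)$ and $Th_{c/d}$. They lie in $\cA_0$, so the class group pairing is defined, and they vanish above $c^+$. Summing over $x$, $\ell$ and $m$, we find that the image of \eqref{master} is
$$
-|D|\sum_d\mu_K(d)\sum_{w\nmid c^+}\big((h_{c/d}^\sigma)-(\infty),Th_{c/d}\big)_w\otimes\N(w),
$$
where $w$ runs over places of $H_{c/d}$. Multiply by $u$, and recall that $|D|T$ acts on $J$ as $Ce_f$. This gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $c=p^s$ and $h=h_c$. All congruences are modulo $p^{s-O(1)}$. Put
$$
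R(\sigma)=\sum_{\sigma_\fb=\sigma}[\fb]_c\log_p\N(\fb),\qquad
S(\sigma)=-\sum_{w\nmid p}\big((h^\sigma)-(\infty),Th\big)_w\log_p\N(w).
$$
Applying $\log_p$ to \eqref{master} computes $CR(\sigma)$. After scaling $(\fa,z)$ by $K^\times$, we may assume that $\fa$ belongs to a fixed finite set. Since $\tau$ is the Artin symbol of an element of $1+p^{s-1}\co_{K,p}$, the element $\sigma\tau$ corresponds to a pair $(\fa,z')$ with $pz'\equiv pz\pmod{\fa^\vee}$.

Consider first the terms with $\ell\ne p$. If $F_p(x;1)$ is replaced by $O_p(L,x)$, they add up to $|D|S(\sigma)$, by Propositions \ref{matching}, \ref{split} and \ref{nonsplit}. By Proposition \ref{matching}(a,c), the error caused by this replacement is the same for $z$ and $z'$.

In a nonzero term with $\ell=p$ we have $x\in\fa^\vee$ and $Q(x)<m$, so $x$ lies in a finite set independent of $s$. The factors $F_r(x;1)$ with $r\ne p$ do not depend on $z$. By Proposition \ref{analytic p}, these terms are congruent for $z$ and $z'$. Therefore
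\begin{equation}\label{difference}
C_0\big(R(\sigma\tau)-R(\sigma)\big)\equiv S(\sigma\tau)-S(\sigma).
\end{equation}

For a function $\Phi$ on $\Gal(H_c/K)$ write $\nabla\Phi(\sigma)=2\Phi(\sigma)-\Phi(\sigma\tau)-\Phi(\sigma\tau^{-1})$. Take $\Phi(\sigma)=\langle h^\sigma,e_fh\rangle$. By Galois invariance of the height,
$$
C_0\nabla\Phi(\sigma)=\langle(\tau-1)h^\sigma,\,T(\tau-1)h\rangle.
$$
Expand the right side by \eqref{height}. The places away from $p$ give $\nabla S(\sigma)$, and those above $p$ are negligible by Proposition \ref{geometric p}. Hence \eqref{difference} gives $\nabla(R-\Phi)\equiv0$. Summing against $\eta$, we obtain
$$
\big(2-\eta(\tau)-\eta(\tau)^{-1}\big)\sum_\sigma\eta(\sigma)\big(R(\sigma)-\Phi(\sigma)\big)\equiv0.
$$
As $\eta$ has conductor $p^s$, $\eta(\tau)$ is a primitive $p$th root of unity, and the first factor divides $p^2$. The theorem follows.
\end{proof}

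\begin{proof}[Proof of Corollary \ref{ordinary}]
We first recall why $\cL_f$ exists with the stated normalization. Let $[\fa]^\alpha_{p^s}$ be defined by \eqref{symbol} with $b(\fb)$ replaced by $\alpha^{\ord_p\N(\fb)}b(\fb')$, where $\fb'$ is the prime-to-$p$ part of $\fb$. Summing the exponentials over a fiber of $\Cl_{p^{s+1}}\to\Cl_{p^s}$ shows that the numbers $\alpha^{-2s}[\fa]^\alpha_{p^s}$, for $s\ge2$, form a distribution $\cL_f$. It has the required values at primitive characters. It is bounded, because $[\fa]^\alpha_{p^s}$ is a combination, with unit coefficients, of symbols $[\mathfrak e\fa,z]$ with $\mathfrak e\mid p\co_K$.

Let $\eta$ have conductor $p^s$. For every Dirichlet character $\psi$ modulo $p^{s-1}$, the character $\eta\cdot(\psi\circ\N)$ has conductor $p^s\co_K$. So the $\eta$-twists of $\cL_f$ and of $\alpha^{-2s}\Theta_{p^s}$ have the same image under the norm to $(\Z/p^{s-1}\Z)^\times$. The left side of the corollary is therefore congruent to $\alpha^{-2s}\Theta'_{p^s}(\eta)$ modulo $p^{s-O(1)}$.

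The canonical pairing on the $f$-component comes from the unit root splitting. It is Hecke equivariant, and its denominators are bounded in the ring class tower; see \cite{Nek93,PR92} and the introduction to \cite{How05}. The $z_s$ are norm compatible, so the right side of the corollary is, like the left, the value at $\eta$ of a bounded measure. The $\eta$-component of $h_{p^{s-1}}$ vanishes, so the right side is $\alpha^{-2s}$ times that of Theorem \ref{A}.

The difference of the two measures thus has valuation at least $s-O(1)$ at every character of conductor $p^s$. By Weierstrass preparation, a nonzero bounded power series has bounded valuation at $\zeta-1$ for roots of unity $\zeta$ of large $p$-power order. Applying this on each component of the Iwasawa algebra shows that the difference is zero.
\end{proof}

\end{document}
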